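# Null controllability of the planar heat equation below Lipschitz regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a spectral inequality of Lebeau–Robbiano type for the operator $\rho\,\partial_t-\operatorname{div}A\nabla$ on a planar Lipschitz domain, and null controllability in arbitrary time from any set of positive measure. The coefficients are bounded, measurable and uniformly elliptic. The only regularity assumed is $\det A\in W^{s,1}$ for some $s>0$. This covers all Hölder coefficients, all BV coefficients, and transmission problems whose interfaces cross, touch the boundary or are fractal. The spectral inequality has cost $e^{C\lambda^\gamma}$ with $\gamma<1$. We also show that no fixed exponent below $1$ works for all ellipticity constants.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded connected Lipschitz domain. Let $A$ be a measurable real symmetric matrix field and $\rho$ a measurable function, with
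$$K^{-1}\le A\le K,\qquad K^{-1}\le\rho\le K. \tag{1.1}$$
Put $L=\operatorname{div}A\nabla$ and $\sigma=\sqrt{\det A}$. Let $P=-\rho^{-1}L$ be the self-adjoint operator on $L^2(\Omega,\rho\,dx)$ with Dirichlet or Neumann conditions. For $0<s<1$ set
$$[\sigma]_{s,\Omega}=\iint_{\Omega\times\Omega}\frac{|\sigma(x)-\sigma(y)|}{|x-y|^{2+s}}\,dx\,dy .$$

### Previous results

Null controllability for smooth coefficients is due to Lebeau–Robbiano [17] and Fursikov–Imanuvilov [12]. The corresponding spectral inequality has cost $e^{C\sqrt\lambda}$ [14]. For rougher data the following is known.

* **Lipschitz coefficients.** Burq and Moyano [8] allow Lipschitz coefficients and measurable control sets. Recent work on singular potentials [16] also assumes a Lipschitz principal part. For the Laplacian, [3] treats Lipschitz domains that are locally star-shaped.
* **Jumps.** Controllability with a jump across a smooth interface was proved in [10] under a monotonicity condition, and by Le Rousseau and Robbiano [19] without it. Carleman estimates for anisotropic jumps are in [18, 9]. Bellassoued and Le Rousseau [6] treat general elliptic transmission problems. All these estimates need a regular interface and coefficients that are at least Lipschitz on each side. Stratified media are treated in [7].
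* **Dimension one.** Alessandrini and Escauriaza [2] allow all bounded measurable coefficients.
* **Dimension three and higher.** Hölder continuity is not enough, because eigenfunctions can have compact support [11].

In the plane, quasiconformal maps give unique continuation for a *single real* solution [1, 20]. That does not control sums of eigenfunctions. The usual remedy adds a variable, which produces a rough operator in three dimensions. To my knowledge, planar null controllability was open for general Hölder coefficients, for BV coefficients, and for piecewise constant coefficients on a general Lipschitz partition.

### New results

**Theorem 1.** *Assume (1.1) and $[\sigma]_{s,\Omega}<\infty$ for some $s\in(0,1)$. There is $\gamma=\gamma(\Omega,K,s)<1$ with the following properties.*

*(a) Let $\omega\subset\Omega$ be open and nonempty, and let $\lambda\ge1$. Every linear combination $y$ of eigenfunctions of $P$ with eigenvalues at most $\lambda$ satisfies*
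$$\|y\|_{L^2(\Omega)}\le e^{C\lambda^\gamma}\|y\|_{L^2(\omega)} .$$

*(b) Let $\omega\subset\Omega$ have positive measure, and let $0<T\le1$. For each $y_0\in L^2(\Omega)$ there is $f\in L^2((0,T)\times\omega)$ such that the solution of*
$$\rho\,\partial_ty-Ly=1_\omega f,\qquad y(0)=y_0,$$
*with the chosen boundary condition, satisfies $y(T)=0$. Moreover $\|f\|\le\exp(CT^{-\gamma/(1-\gamma)})\|y_0\|$.*

*The constant $C$ depends only on $\Omega,\omega,K,s$ and $[\sigma]_{s,\Omega}$.*

For any measurable $\rho$ satisfying (1.1), the theorem applies in each of these cases:

* $A$ is Hölder continuous of any exponent, or $A\in BV$.
* $A$ is Hölder on each of finitely many pieces whose boundaries have upper Minkowski dimension less than $2$. The pieces may meet each other and $\partial\Omega$ in any way.
* $\det A=1$. This includes the Laplace–Beltrami operator of every uniformly elliptic $L^\infty$ metric.

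Theorem 1 follows from a local result for vector-valued functions.

**Theorem 2.** *There is $R_*=R_*(K)$ with the following property. Let $\lambda\ge1$, and let $U\in H^1_{\rm loc}(B_{R_*};\mathbb R^n)$ satisfy $|U|\le1$ and $|LU|\le\lambda|U|$.*

*(a) For every measurable $A$ satisfying (1.1), every $\varepsilon>0$ and every $E\subset B_1$ with $|E|\ge e_0>0$,*
$$\sup_{B_2}|U|\le e^{C\lambda^{1+\varepsilon}}\big(\sup_E|U|\big)^\theta .$$
*Here $C,\theta>0$ depend only on $K,\varepsilon,e_0$.*

*(b) If $[\sigma]_{s,B_{R_*}}\le\lambda^{s/8}$, then*
$$\sup_{B_2}|U|\le e^{C\lambda^{\gamma}}\big(\sup_{B_1}|U|\big)^\theta .$$
*Here $C,\theta>0$ and $\gamma<1$ depend only on $K,s$.*

The constants do not depend on $n$, and this is essential below. The loss of the classical exponent $1/2$ cannot be avoided.

**Theorem 3.** *Let $\gamma<1$. On the unit disc there are $A,\rho$ satisfying (1.1) for some $K$, with $\det A=1$, a nonempty open set $\omega$, and Dirichlet eigenfunctions $y_k$ with eigenvalues $\lambda_k\to\infty$, such that*
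$$\|y_k\|_{L^2(\omega)}\le e^{-\lambda_k^\gamma}\|y_k\|_{L^2(\Omega)} .$$

I do not determine the best $\gamma$ for given $K,s$. Nor do I prove null controllability when $\det A$ is merely measurable: in that case the method gives only Theorem 2(a).

### Method

The proof has three main ingredients.

1. A Carleman weight is obtained from a nonlinear equation that adds convexity where the weight's own gradient is small (Lemma 5). This gives a sublinear cost for $L^p$ potentials, for every $p>1$.
2. Quasiconformal coordinates can be adapted to only one real function at a time. We adapt them to a random Gaussian projection of $U$. Auxiliary functions compensate where the projection is atypically small (Sections 4 and 5).
3. Theorem 2 is applied to $U=((P/2\lambda)^jy)_{j\le n}$. This replaces the extra variable (Section 6).

Adapting the conformal structure to one solution goes back to Bers and Nirenberg (see [1, 4]). The radius function in Lemma 4 is of Fefferman–Phong–Shen type [23]. Carleman weights that depend on the coefficients appear in [15]. The final telescoping argument is Miller's [21].

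## 2. Conventions and standard facts

Discs centred at $0$ are denoted by $B_r$ in the original variable $x$, and by $D_r$ in a flat complex variable $z$. Put $\Gamma=\frac1{2\pi}\log|z|$.

Constants, including those in $\lesssim$, may depend on $K$, $s$, and fixed radii and exponents. They never depend on $n$, on the functions, or on the parameters $\lambda,N,M,\tau$. We may always assume that $\lambda$ is large.

### Elliptic estimates

Let $|LU|\le\lambda|U|$ and $w=|U|$. For $B=B(x,h)$ with $\lambda h^2\le1$, and for $t,\eta>0$,
$$\sup_Bw^t\le C_t\,h^{-2}\int_{2B}w^t, \tag{2.1}$$
$$|U(y)-U(x)|\lesssim(|y-x|/h)^\alpha\sup_Bw\quad(y\in B), \tag{2.2}$$
$$\int_{B\cap\{w\le\eta\}}|\nabla U|^2\lesssim\eta\sup_{2B}w . \tag{2.3}$$
Here $\alpha=\alpha(K)>0$.

Indeed, $w_\eta=(\eta^2+w^2)^{1/2}$ satisfies
$$Lw_\eta\ge K^{-1}\eta^2w_\eta^{-3}|\nabla U|^2-\lambda w .$$
Letting $\eta\to0$ shows that $w$ is a subsolution, so (2.1) is the local maximum principle [13, Ch. 4]. Testing against a cutoff and using Caccioppoli's inequality gives (2.3). Finally, (2.2) is the De Giorgi estimate applied to $e\cdot U$ for unit vectors $e$.

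### Quasiconformal coordinates

We use the following facts from [4]. Let $A'$ be symmetric and measurable, with $\det A'=1$ and $K^{-3}\le A'\le K^3$, and extend it by the identity. There is a quasiconformal homeomorphism $\chi$ of the plane, with Jacobian $J$, such that $D\chi\,A'D\chi^T=J\,\mathrm{Id}$.

We say that $\chi$ is *normalized at* $\varrho$ if $\chi(0)=0$ and $\max_{|x|=\varrho}|\chi|=1$. There are $r_*\in(0,1)$, $R\ge1$ and $p\in(1,2)$, depending only on $K$, such that then
$$D_{r_*}\subset\chi(B_{\varrho/6}),\quad\chi(B_\varrho)\subset D_1,\quad D_9\subset\chi(B_{R\varrho}),\quad\int_{B_{R\varrho}}(J^p+J^{1-p})\lesssim1. \tag{2.4}$$
On these sets $\chi$ and $\chi^{-1}$ are uniformly Hölder. They map sets of measure $\eta$ to sets of measure $\lesssim\eta^c$. These exponents depend only on $K$.

We use the same letter for a function in the coordinates $x$ and $z=\chi(x)$. The space $H^1$ is preserved. For complex $Z$ put
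$$\mathcal D_{A'}Z=\nabla\operatorname{Im}Z-(A'\nabla\operatorname{Re}Z)^\perp ,$$
where $\perp$ is rotation by $\pi/2$. Then
$$\operatorname{div}A'\nabla_xu=J\Delta_zu,\qquad|\nabla_xu|\asymp J^{1/2}|\nabla_zu|,\qquad|\mathcal D_{A'}Z|\asymp J^{1/2}|\bar\partial Z|. \tag{2.5}$$

Coefficients denoted by $b$ or $\beta$ transform like gradients: $b_x=J^{1/2}b_z$. By (2.4) and Hölder's inequality, for each $q>1$ there is $q'>1$ such that
$$\|b_z^2\|_{q'}\lesssim\|b_x^2\|_q,\qquad\|b_x^2\|_{q'}\lesssim\|b_z^2\|_q . \tag{2.6}$$

Fix a function $\tilde\sigma$ with $K^{-1}\le\tilde\sigma\le K$ and $|\nabla\tilde\sigma|\lesssim\lambda^{1/4}$. For a real function $u$, let $e$ be the unit vector in the direction of $A^{1/2}\nabla u$, or a fixed unit vector where $\nabla u=0$. Set
$$A_u=A^{1/2}\big(\tilde\sigma^{-1}e\otimes e+\tilde\sigma\sigma^{-2}e^\perp\otimes e^\perp\big)A^{1/2}.$$
This is an admissible choice of $A'$, and $\tilde\sigma A_u\nabla u=A\nabla u$. Hence
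$$|\operatorname{div}A_u\nabla u|\lesssim|Lu|+\lambda^{1/4}|\nabla u|,\qquad|A_u-A/\sigma|\lesssim|\sigma-\tilde\sigma|. \tag{2.7}$$

### Gaussian variables

Let $X_1,X$ be centred and jointly Gaussian. Suppose that $X_1$ has standard deviation $d>0$ and that $\operatorname{Var}X\le1$. For $y>0$, $t>1$ and $j\ge0$,
$$\mathbb P(|X_1|\le y)\le\frac yd,\qquad\mathbb E\frac{(1+|X|)^j}{(|X_1|+y)^t}\le C_{j,t}\frac{y^{1-t}}d . \tag{2.8}$$
For the second bound, the conditional expectation of the numerator given $X_1$ is $\lesssim(1+|X_1|/d)^j$. Its product with the density of $X_1$ is $\lesssim1/d$.

## 3. Estimates in flat coordinates

### 3.1 Reduction to a first-order inequality

**Lemma 4.** *Let $Y=(u,Z)\in H^1\cap L^\infty(D_8)$ be continuous, where $u$ is real and $Z$ has one or two complex components. Let $1<q\le2$, $N\ge1$, $\|b^2\|_q\le N$ and $h\in L^\infty$. Suppose that*
$$|\Delta u|\le b|\nabla u|+b^2|Y|+h,\qquad|\bar\partial Z|\le C|\nabla u|+b|Y| .$$
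*Fix $t\in(1,q)$. There are a complex vector function $F\in W^{1,2t}_{\rm loc}(D_8)$ and a function $\beta\ge b+\sqrt N$ such that $\|\beta^2\|_t\lesssim N$ and*
$$|\bar\partial F|\le\beta|F|+h,\qquad|F|\le|\nabla u|+\beta|Y|\lesssim N^{-1/2}\beta|F| . \tag{3.1}$$

*Proof.* Since $|\nabla u|=2|\partial u|=2|\bar\partial u|$, we can write
$$\bar\partial\partial u=a\,\partial u+VY+h_1,\qquad\bar\partial Y=e\,\partial u+WY .$$
Here $a$ is a scalar, $V$ a row, $e$ a column and $W$ a matrix. They are measurable, with $|a|,|W|\le b$, $|V|\le b^2$, $|e|\lesssim1$ and $|h_1|\le h$. Extend them and $b$ by zero. Then replace $b$ by $b+\sqrt N$ on all of $\mathbb C$.

For a small constant $\epsilon>0$, define $r(z)$ by
$$r^{2t-2}\int_{D(z,10r)}b^{2t}=\epsilon^{2t}.$$
Comparison of nested discs shows that $r$ is $\frac1{10}$-Lipschitz. The function $m=1/r$ is bounded, with $m\ge\sqrt N$ and $|\nabla m|\le m^2$. Also $m^{2t}$ is at most $C_\epsilon$ times the maximal function of $b^{2t}$. As $t<q$, this gives $\|m^2\|_{L^q(D_9)}\le C_\epsilon N$.

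For $j=1,2$ define
$$\|g\|_{(j)}=\sup_z\,r(z)^j\Big(\frac1{\pi r(z)^2}\int_{D(z,r(z))}|g|^{2t/j}\Big)^{j/2t}.$$
Then $\|b\|_{(1)}\le\epsilon$ and $\|g_1g_2\|_{(2)}\le\|g_1\|_{(1)}\|g_2\|_{(1)}$.

Take a smooth $\psi$ that equals $1$ near $0$ and vanishes beyond $1/2$. Put
$$Tg(z)=\frac1\pi\int\psi\Big(\frac{|z-\zeta|}{r(\zeta)}\Big)\frac{g(\zeta)}{z-\zeta}\,d\zeta ,$$
where $d\zeta$ is area measure. On the support of the kernel, $|z-\zeta|\le r(z)\asymp r(\zeta)$. The function $1/|z|$ is locally in $L^{2t/(2t-1)}$. Young's inequality and direct differentiation therefore give
$$\|Tg\|_{(1)}\le C\|g\|_{(2)},\qquad|\bar\partial Tg-g|\le Cm^2\|g\|_{(2)},$$
with $C$ independent of $\epsilon$.

For small $\epsilon$, the map
$$\Theta\mapsto T\big(V+(a-\Theta e)\Theta-\Theta W\big)$$
is thus a contraction on the set of rows with $\|\Theta\|_{(1)}\le\epsilon$. Let $\Theta$ be its fixed point. Integrating the local bounds over $z$ gives $\int_{D_8}|\Theta|^{2t}\lesssim\int_{D_9}m^{2t}$.

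The function $f=\partial u-\Theta Y$ belongs to $L^2$ and satisfies
$$\bar\partial f=(a-\Theta e)f+\big(V+(a-\Theta e)\Theta-\Theta W-\bar\partial\Theta\big)Y+h_1 .$$
The coefficient of $Y$ is $O(m^2)$, and $a-\Theta e\in L^{2t}$ with $2t>2$. Multiplying $f$ by the exponential of minus the Cauchy transform of $a-\Theta e$ gives a function with bounded $\bar\partial$-derivative. So $f\in W^{1,2t}_{\rm loc}$. It follows that $\bar\partial Y\in L^{2t}_{\rm loc}$, and hence $Y\in W^{1,2t}_{\rm loc}$.

Now take $F=(mY,f)$ and $\beta=C(m+b+|\Theta|)$. The two equations give the first part of (3.1). The second part follows from $\partial u=f+\Theta Y$ and $m\ge\sqrt N$. ∎

### 3.2 The weight

**Lemma 5.** *There is an absolute constant $\delta\in(0,\frac1{16})$ with the following property. Fix a compact annulus $\mathcal A$ centred at $0$ and not containing $0$, and fix $q>1$ and $0<c\le\delta$. Let $\nu_0\ge0$ be supported in $\mathcal A$, with $\|\nu_0\|_q\lesssim\lambda^{1-c}$. Put $H=\lambda^{1+4\delta}$. For large $\lambda$ and every $\tau\ge0$ there is $\phi\in W^{2,q}_{\rm loc}(\mathbb C\setminus0)$ such that, on $\mathcal A$,*
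$$\Delta\phi\ge\nu_0,\qquad\Delta\phi+|\nabla\phi|^2\ge H,\qquad\big|\phi+\tau\log|z|\big|\lesssim\lambda^{1-c/2}.$$

*Proof.* We solve
$$\phi=-\tau\log|z|+\Gamma*(\nu_0+\nu),\qquad\nu=1_{\mathcal A}\,(H-|\nabla\phi|^2)_+ .$$
This is a fixed point problem on the convex set $\{0\le\nu\le H\}\subset L^2(\mathcal A)$. The map $\nu\mapsto\nabla\Gamma*\nu$ is compact on $L^2(\mathcal A)$, and $\xi\mapsto(H-|\xi|^2)_+$ is Lipschitz. Schauder's theorem gives a solution. It satisfies the first two inequalities.

We claim that $m:=\int\nu\lesssim\lambda^{1-c}$. We may suppose that $m\ge\lambda^{1-c}$.

Choose a smooth function $0\le\vartheta\le1$ with $\vartheta(t)=1$ for $t\le\lambda^{5/8}$, $\vartheta(t)=0$ for $t\ge\lambda^{3/4}$, and $|t\vartheta'(t)|\le9/\log\lambda$. Let $\psi$ be a cutoff that equals $1$ on $\mathcal A$ and is supported in a slightly larger annulus $\mathcal A'$.

Where $\nu>0$ we have $|\nabla\phi|\le\sqrt H\le\lambda^{5/8}$. Also $\Delta\phi\ge\nu$ on $\mathcal A'$. Integrating by parts,
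$$m\le\int\psi\,\vartheta(|\nabla\phi|)\Delta\phi\le C\lambda^{3/4}+\frac9{\log\lambda}\int_{\mathcal A'\cap\{|\nabla\phi|\le\lambda^{3/4}\}}|D^2\phi| . \tag{3.2}$$
We estimate the three contributions to $D^2\phi$.

On the domain of integration, $\tau\lesssim\lambda^{3/4}+|\nabla\Gamma*(\nu_0+\nu)|$. So $\tau\log|z|$ contributes at most $Cm$ to the integral, uniformly in $\tau$.

The term $\Gamma*\nu_0$ contributes at most $C\|\nu_0\|_q\le Cm$.

For $\Gamma*\nu$, use the Calderón–Zygmund inequality in $L^t$, where $1-1/t=1/(\delta\log\lambda)$. Its constant is at most $C_0\delta\log\lambda$, with $C_0$ absolute. For large $\lambda$ we have $|\mathcal A'|H/m\le\lambda^{6\delta}$. Hence
$$\|D^2\Gamma*\nu\|_{L^1(\mathcal A')}\le C_0\delta\log\lambda\cdot m\,(|\mathcal A'|H/m)^{1-1/t}\le e^6C_0\delta\,m\log\lambda .$$

Thus (3.2) gives
$$m\le C\lambda^{3/4}+Cm/\log\lambda+9e^6C_0\delta\,m .$$
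The claim follows if $9e^6C_0\delta\le\frac12$.

Finally, for a fixed $t>1$ close to $1$,
$$\|\Gamma*(\nu_0+\nu)\|_{L^\infty(\mathcal A)}\lesssim\|\nu_0\|_q+H^{1-1/t}m^{1/t}\lesssim\lambda^{1-c/2}.\qquad∎$$

### 3.3 A sublinear three-disc inequality

**Proposition 6.** *Put $\delta_0=\delta(p-1)/(4p)$, and fix $q>1$ and $c>0$. Let $Y=(u,v,Z)\in H^1\cap L^\infty(D_8)$ be continuous, with $u,v$ real and $Z$ complex. Suppose that*
$$|\Delta u|\le V(|u|+|v|)+b|\nabla u|+b^2|Y|,\qquad|\nabla v|+|\bar\partial Z|\le C|\nabla u|+b|Y| ,$$
*where $\|V\|_p\lesssim\lambda^{1+\delta_0}$ and $\|b^2\|_q\lesssim\lambda^{1-c}$. Put $S(r)=\|\nabla u\|_{L^2(D_r)}+\|Y\|_{L^\infty(D_r)}$. Then, for some $\gamma=\gamma(p,q,c)<1$ and all $\tau\ge0$,*
$$\|u\|_{L^2(D_1)}\le e^{C\lambda^\gamma}\big((2/r_*)^\tau S(r_*)+2^{-\tau}S(3)\big).$$

*Proof.* We may assume $q\le(p+1)/2$. Then
$$\int_{V>\lambda^{1+\delta}}V^q\lesssim\lambda^{(1+\delta_0)p-(1+\delta)(p-q)}\le\lambda^{q-\delta(p-1)/4}.$$
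After decreasing $c$, we can include this part of $V$ in $b^2$. So we may assume that $V=\lambda^{1+\delta}$ and $c\le\delta$.

Put $y=(u,v)$. Apply Lemma 4 with $N=C\lambda^{1-c}$ and $h=2\lambda^{1+\delta}|y|$. Then apply Lemma 5 on $\mathcal A=\{r_*/2\le|z|\le3\}$ with $\nu_0=7\beta^21_{\mathcal A}$.

Let $\|\cdot\|_\phi$ be the norm of $L^2(e^{2\phi})$. For bounded $g\in H^1$ with compact support in $\mathcal A$,
$$\int\Delta\phi\,|g|^2e^{2\phi}\le2\|\bar\partial g\|_\phi^2,\qquad\int(\Delta\phi+|\nabla\phi|^2)|g|^2e^{2\phi}\le\|\nabla g\|_\phi^2 . \tag{3.3}$$
These are the Carleman–Hörmander and Hardy inequalities. With $g_1=e^\phi g$, they follow from the identities
$$\|\bar\partial g_1-g_1\bar\partial\phi\|_2^2=\|\partial g_1+g_1\partial\phi\|_2^2+\tfrac12\int\Delta\phi\,|g_1|^2,$$
$$\|\nabla g_1-g_1\nabla\phi\|_2^2=\|\nabla g_1\|_2^2+\int(\Delta\phi+|\nabla\phi|^2)|g_1|^2 ,$$
which extend to our regularity by mollification.

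Let $\psi$ be a cutoff supported in $\mathcal A$ and equal to $1$ on $r_*\le|z|\le2$. The first inequality in (3.3), applied to $\psi F$, together with (3.1) and $\Delta\phi\ge7\beta^2$, gives
$$\|\beta\psi F\|_\phi^2\lesssim\lambda^{2+2\delta}\|\psi y\|_\phi^2+\|F\nabla\psi\|_\phi^2 .$$
By (3.1), $|\nabla y|\lesssim N^{-1/2}\beta|F|$ and $|y|\lesssim N^{-1/2}|F|$. The second inequality in (3.3), applied to $\psi y$, therefore gives
$$HN\|\psi y\|_\phi^2\lesssim\|\beta\psi F\|_\phi^2+\|F\nabla\psi\|_\phi^2 .$$
Since $HN\gtrsim\lambda^{2+3\delta}$, we conclude that $\|\psi y\|_\phi\lesssim\|F\nabla\psi\|_\phi$.

It remains to use $\|F\|_{L^2(D_r)}\lesssim\sqrt\lambda\,S(r)$ and the bound on $\phi+\tau\log|z|$. On $D_{r_*}$ we simply use $|u|\le S(r_*)$. This proves the proposition with $\gamma=1-c/2$. ∎

### 3.4 The structure of $\log|F|$

**Lemma 7.** *Let $q>1$ and $N\ge1$. Let $F\in W^{1,2q}_{\rm loc}(D_8)$ be a nowhere vanishing complex vector function with $|\bar\partial F|\le\beta|F|$ and $\|\beta^2\|_q\le N$.*

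*(a) On $D_7$, $\log|F|$ differs from a subharmonic function by $O(N)$.*

*(b) Suppose also that $\|\log|F|\|_1\le N$, and let $\ell\le N^{-1/2}/100$. Among the grid squares of side $\ell$ that meet $D_1$, one can discard a family of total area $\lesssim\ell\sqrt N\log(1/\ell)$ so that each remaining square $Q$ has a real affine function $a_Q$ with*
$$|F|\lesssim e^{a_Q}\text{ on }3Q,\qquad\int_Q\big(e^{a_Q}/|F|\big)^4\lesssim\ell^2,\qquad|\nabla a_Q|\le\sqrt N/\ell . \tag{3.4}$$

*Proof.* Let $\pi_F$ be the projection orthogonal to $F$. Regard $\Xi=2\langle\bar\partial F,F\rangle/|F|^2$ as a vector field. A direct computation for smooth $F$, followed by approximation, gives
$$\Delta\log|F|=\operatorname{div}\Xi+2\,\frac{|\pi_F\partial F|^2-|\pi_F\bar\partial F|^2}{|F|^2}=\operatorname{div}\Xi+\nu-2\beta^2 ,$$
where $\nu\ge0$ and $|\Xi|\le2\beta$. Restrict $\Xi,\nu,\beta$ to $D_7$. Then
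$$\log|F|=\mathcal H+\Gamma*(\nu-2\beta^2)+\nabla\Gamma*\Xi\quad\text{in }D_7 ,$$
with $\mathcal H$ harmonic. The potentials of $\beta^2$ and $\Xi$ are $O(N)$ by Hölder's inequality. This proves (a).

In case (b), testing against a cutoff gives $\int_{D_7}\nu\lesssim N$. Hence $\|\mathcal H\|_{C^2(D_2)}\lesssim N$.

Let $z_Q$ be the centre of $Q$. Put $d_Q(\zeta)=\ell+|\zeta-z_Q|$ and $Q^*=D(z_Q,10\ell)$, and set
$$\delta_Q=\ell^2N+\ell^2\int\Big(\frac{\nu+\beta^2}{d_Q^2}+\frac\beta{d_Q^3}\Big)+\ell^{1-1/q}\|\beta\|_{L^{2q}(Q^*)}.$$
Summing the kernels, and using Hölder's inequality for the last term, gives
$$\sum_Q\ell^2\delta_Q\lesssim\ell\sqrt N\log(1/\ell).$$
Discard the squares with $\delta_Q>1/121$.

On each remaining square, split the potentials into a near part coming from $Q^*$ and a far part. In the near part use the kernel $\frac1{2\pi}\log(|z-\zeta|/20\ell)$ in place of $\Gamma$, and move the resulting constant to the far part. Let $a_Q$ be the first-order Taylor polynomial at $z_Q$ of $\mathcal H$ plus the far part.

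On $3Q$ the Taylor remainder is $O(\delta_Q)$. So are the near potentials of $\beta^2$ and $\Xi$. The near potential of $\nu$ is nonpositive, and $\int_{Q^*}\nu\le1$. Its sign gives the first bound in (3.4). Jensen's inequality gives the second, because $|z|^{-4/2\pi}$ is locally integrable.

Summing the kernels once more gives $\sum_Q\ell^2|\nabla a_Q|\lesssim N\log(1/\ell)$. So we may also discard the squares on which the third bound fails. ∎

## 4. Arbitrary measurable coefficients

In this section $|LU|\le\lambda w$, where $w=|U|$, and
$$e^{-M}\le w\le2,\qquad1\le M\le\lambda^2 .$$
The lower bound will be arranged by appending a constant component to $U$. Define
$$r(x)=\sup\Big\{h\le1:\inf_{B(x,h)}w\ge\tfrac12w(x)\Big\},\qquad\mu=\lambda+r^{-2}.$$
By continuity, $r$ is bounded below on compact sets. Also put
$$d(x)=\sup_{0<h\le\lambda^{-1/2}}h\inf_{B(x,h)}w^{1/2},\qquad v_0=\lambda d^2 .$$
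Comparison of nested discs gives $d(x')\ge d(x)-|x-x'|\,w(x)^{1/2}$. Hence $v_0$ is Lipschitz, and
$$\frac{\lambda w}{2\mu}\le v_0\le w,\qquad|\nabla v_0|^2\le4\lambda wv_0 . \tag{4.1}$$

Let $g$ be a standard Gaussian vector in $\mathbb R^n$. Set $u=g\cdot U$ and $X=Lu/(\lambda w)$. At each point $u$ has standard deviation $w$, and $\operatorname{Var}X\le1$. For $\Lambda\ge1$ put
$$b_\Lambda^2=\frac{\lambda w(1+|X|)^2}{|u|+v_0/\Lambda}.$$
By (4.1) and (2.8), for $q>1$,
$$|Lu|\le b_\Lambda^2\Big(|u|+\frac{v_0}\Lambda\Big),\qquad\frac{|\nabla v_0|}\Lambda\le\frac{2b_\Lambda}{\sqrt\Lambda}\Big(|u|+\frac{v_0}\Lambda\Big),\qquad\mathbb E\,b_\Lambda^{2q}\lesssim\lambda(\Lambda\mu)^{q-1}. \tag{4.2}$$

**Lemma 8.** *Let $1\le\varrho\le3R$ and $1<q\le2$, and let $U$ be defined on $B_{R\varrho+2}$. Let $N\ge\lambda$ satisfy $\lambda\int_{B_{R\varrho}}\mu^{q-1}\lesssim N^q$. There is a realization of $u$ such that*
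$$\int_{B_{R\varrho}}(w/|u|)^{1/2}\,dx\lesssim1 \tag{4.3}$$
*and such that the following holds on $D_8$, in the coordinates of $A_u$ normalized at $\varrho$. There are $q'>1$, a nowhere vanishing $F\in W^{1,2q'}_{\rm loc}$, and functions $\beta\ge\sqrt N$ and $G$, with*
$$|\bar\partial F|\le\beta|F|,\qquad\|\beta^2\|_{q'}\lesssim N,\qquad\|G\|_4\lesssim1,$$
$$|\nabla u|+\beta|u|\lesssim N^{-1/2}\beta|F|,\qquad|F|\le G\,(|\nabla U|+\beta w). \tag{4.4}$$
*Moreover $\|F\|_1\lesssim\sqrt N$ and $\|\log|F|\|_1\lesssim M+N$.*

*Proof.* Take $\Lambda=1$. Put $G=C(1+|u|/w+|\nabla u|/|\nabla U|)$, with $0/0=0$. At each point all moments of $G$ are bounded, and so is the expectation of $(w/|u|)^{1/2}$.

By (4.2) and Markov's inequality, some realization satisfies (4.3), $\|b_\Lambda^2\|_q\lesssim N$, and $\int G^{4p/(p-1)}dx\lesssim1$. By (2.4), the last bound gives $\|G\|_{L^4(dz)}\lesssim1$.

By (2.5)–(2.7) and (4.2), Lemma 4 applies to $Y=(u,v_0)$, with $b=C(b_\Lambda+\lambda^{1/4})$ and $h=0$. This gives $F$, $\beta$ and (4.4). Since $v_0>0$, $F$ has no zeros.

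By (2.3), $\|\nabla U\|_2\lesssim\sqrt\lambda$. So $\|F\|_1\lesssim\sqrt N$. Finally,
$$-\log|F|\le C+M+\log^+(w/|u|),$$
and the last term has bounded integral in $dz$ by (4.3) and (2.4). ∎

The next lemma removes the unknown quantity $\int\mu^{q-1}$ from Lemma 8.

**Lemma 9.** *There is $\kappa=\kappa(K)\in(0,1)$ such that $\int_{B_\varrho}\mu^\kappa\lesssim\lambda$ whenever $U$ is defined on $B_{\varrho+3}$.*

*Proof.* We first show that, for $U$ defined on $B_{R+2}$,
$$\int_{B_1}r^{-2\kappa}\lesssim N^{1/2},\qquad\text{where }N=\lambda\Big(1+\int_{B_R}r^{-2\kappa}\Big). \tag{4.5}$$
Apply Lemma 8 with this $N$ and with $\varrho=1$, $\tilde\sigma=1$, $q=1+\kappa$.

Let $0<\eta<1$ and $\Pi=N/\eta$. Below, $c$ and the $C_i$ depend only on $K$. In particular they do not depend on $q$, so $\kappa$ can be chosen at the end.

Apply Lemma 7(b) with $CN^2$ in place of $N$ and with $\ell=\Pi^{-2}$. Then $|\nabla a_Q|\lesssim\Pi^3$. By (3.4), (4.4) and Chebyshev's inequality, every $z\in D_1$ outside a set of area $\lesssim\eta$ satisfies
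$$\sup_{D(z,\Pi^{-3})}|u|\lesssim e^{a_Q(z)}\le\Pi\,|F(z)|\le\Pi^{3}\,(w+|\nabla_zU|)(z).$$

Return to the variable $x$, and also discard the set $\{J<\eta\}$. Choose $h=\Pi^{-C_1}$ so that $16\lambda h^2\le1$ and $\chi(B(x,4h))\subset D(\chi(x),\Pi^{-3})$. By (2.1) with $t=1/2$, and by (4.3),
$$\sup_{B(x,2h)}w\lesssim h^{-4}\sup_{B(x,4h)}|u| .$$
So, with $T=\Pi^{C_2}$, every $x\in B_1$ outside a set of measure $\lesssim\eta^c$ satisfies
$$\sup_{B(x,2h)}w\le T\,(w+|\nabla U|)(x). \tag{4.6}$$
We may take $c\le1$.

Cover $B_1$ by $O(h^{-2})$ discs $B'$ of radius $h/2$. Put $S'=\sup_{2B'}w$ and $t=\eta h^2T^{-2}$. For $x\in B'$ we have $B(x,h/2)\subset2B'\subset B(x,2h)$.

If $x\in B'$ satisfies (4.6) and $w(x)\le tS'$, then $|\nabla U(x)|\ge S'/2T$. By (2.3), such points occupy measure $\lesssim T^2t=\eta h^2$ in each $B'$. At the other points satisfying (4.6) we have $\sup_{B(x,h/2)}w\le w(x)/t$. There (2.2) gives $r(x)\gtrsim ht^{1/\alpha}$.

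We have shown that
$$\big|\{x\in B_1:\ 1/r>(N/\eta)^{C_3}\}\big|\lesssim\eta^c\qquad(0<\eta<1).$$
So $r^{-c/C_3}$ has weak $L^1$ norm $\lesssim N$. This gives (4.5) with $\kappa=c/(4C_3)$.

For $h\le1$, the function $U(x+h\,\cdot)$ satisfies the same hypotheses with the same $\lambda$. Its radius function is $\min(1,r/h)$. So (4.5) gives
$$\int_{B(x,h)}r^{-2\kappa}\lesssim\lambda^{1/2}\Big(1+\int_{B(x,Rh)}r^{-2\kappa}\Big)^{1/2}.$$
Let $I(t)=1+\int_{B_t}r^{-2\kappa}$, which is finite. Covering $B_t$ by discs of radius $(t'-t)/(R+2)$, we get, for $\varrho\le t<t'\le\varrho+1$,
$$I(t)\le C(t'-t)^{-2}\lambda^{1/2}I(t')^{1/2}\le\tfrac12I(t')+C\lambda(t'-t)^{-4}.$$
The standard iteration lemma [13, Ch. 4] yields $I(\varrho)\lesssim\lambda$. ∎

Set $R_*=3R^2+3$. By Lemma 9 and Hölder's inequality, for $E\subset B_{3R^2}$ and $0<q-1\le\kappa/2$,
$$\int_E\mu^{q-1}\lesssim|E|^{1/2}\lambda^{(q-1)/\kappa}. \tag{4.7}$$
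Taking $q$ close to $1$, we see that **Lemma 8 applies with $N=\lambda^{1+\varepsilon}$, for every fixed $\varepsilon>0$.**

### Proof of Theorem 2(a)

We may assume $\varepsilon\le\frac12$. Suppose that $\sup_E|U|\le e^{-M}$ with $M\ge1$. Append the constant component $e^{-M}$ to $U$. It suffices to prove
$$\sup_{B_2}w\le\exp(C\lambda^{1+\varepsilon}-\theta M).$$
In doing so we may replace $\lambda$ by $\max(\lambda,\sqrt M)$, because $M^{3/4}=o(M)$.

Apply Lemma 8 with $\varrho=3$, $\tilde\sigma=1$ and $N=\lambda^{1+\varepsilon}$. Summing (2.3) over discs of radius $\lambda^{-1/2}$ gives $\int_E|\nabla U|^2\lesssim\lambda e^{-M}$. By (4.4),
$$\int_{\chi(E)}|F|\lesssim\sqrt N\,e^{-M/2}.$$
Also $|\chi(E)|\gtrsim1$.

Let $\Psi$ be the subharmonic function of Lemma 7(a). Since $\|F\|_1\lesssim\sqrt N$, we have $\Psi\le C'N$ on $D_3$. For $z\in D_1$, the mean value inequality on $D(z,2)$ and Jensen's inequality give
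$$\Psi(z)-C'N\le\frac1{4\pi}\int_{\chi(E)}(\Psi-C'N)\le CN-\theta M .$$
Hence $|u|\le e^{CN-\theta M}$ on $B_3$. Now (4.3) and (2.1) with $t=1/2$ give the required bound on $w$. ∎

## 5. Proof of Theorem 2(b)

Suppose that $\sup_{B_1}|U|\le e^{-M}$ with $M\ge1$, and append the component $e^{-M}$. It suffices to prove
$$\sup_{B_2}w\le\exp(C\lambda^\gamma-\theta M).$$
Since $M^\gamma=o(M)$, we may enlarge $\lambda$ so that $M\le\lambda$.

Let $\tilde\sigma$ be a mollification of $\sigma$ at scale $\lambda^{-1/4}$, and put $\varsigma=|\sigma-\tilde\sigma|$. Then
$$\|\varsigma\|_1\lesssim\lambda^{-s/4}[\sigma]_{s,B_{R_*}}\le\lambda^{-s/8}.$$
Put $\Lambda=\lambda^\varepsilon$. By Hölder's inequality we can fix $\varepsilon=\varepsilon(K,s)>0$ so small that, for every Jacobian as in (2.4),
$$25\varepsilon\le\delta_0,\qquad\int\varsigma^6J\,dx\lesssim\Lambda^{-40}. \tag{5.1}$$

We use the Gaussian projection twice. A first realization locates the regions where $U$ behaves like an exponential. A second realization is then inserted in Proposition 6.

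### Step 1. The local frequency

Apply Lemma 8 with $\varrho=3R$ and $N=\lambda\Lambda$. Call the realization $u_0$, its coordinate map $\chi_0$, and the Jacobian $J_0$. These objects and $F,\beta,G$ are fixed from now on. In Steps 1–3 derivatives are taken in $z=\chi_0(x)$ unless we indicate otherwise.

Apply Lemma 7(b) with $CN$ in place of $N$ and with $\ell=\lambda^{-1/2}\Lambda^{-1}$. The discarded area is $\lesssim\Lambda^{-1/2}\log\lambda$. On a retained square $Q$ write
$$a=a_Q,\qquad k=|\nabla a|+\ell^{-1}\le\lambda^2,\qquad\psi=\operatorname{dist}(\cdot,\partial Q)/\ell .$$
Call $Q$ *high* if $k\ge\lambda^{1/2}\Lambda^8$, and *low* otherwise.

Apply the Hardy inequality in (3.3) with weight $\phi=-a$ to $u_0$ times a cutoff for $Q$ in $3Q$. With (3.4) and (4.4), this gives
$$k^2\int_Qu_0^2e^{-2a}\lesssim\int_{3Q}\big(|\nabla u_0|^2+\ell^{-2}u_0^2\big)e^{-2a}\lesssim\frac1N\int_{3Q}(\beta^2+\ell^{-2}).$$
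The sum of the right sides over all $Q$ is $\lesssim\Lambda$.

By Chebyshev's inequality, there is therefore a set $E\subset B_{3R}$ with $|E|\lesssim\lambda^{-c}$ and the following property. Each point of $B_{3R}\setminus E$ corresponds to a point of a retained square, and there
$$k|u_0|\le\Lambda e^a,\quad w\le\Lambda|u_0|,\quad e^a\le\Lambda|F|,\quad G\le\Lambda,\quad\beta\le\lambda^{1/2}\Lambda,\quad\psi\ge\Lambda^{-1},\quad J_0\ge\Lambda^{-2}.$$
At such points (4.4) gives $e^a\le\Lambda^2|\nabla_zU|+\lambda^{1/2}\Lambda^5e^a/k$. Consequently, off $E$,
$$w\le\Lambda^2e^a/k,\qquad\text{and}\qquad|\nabla_xU|\gtrsim\Lambda^{-3}e^a\ \text{ on high squares}. \tag{5.2}$$

### Step 2. Auxiliary functions

Let $a^*$ be a harmonic conjugate of $a$. Define
$$Z=\lambda\Lambda^{18}k^{-3}\psi^4e^{a+ia^*}\ \text{ on high squares},\qquad v_1=\lambda\Lambda^{-2}k^{-3}\psi^4e^a\ \text{ on low squares},$$
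and set each of them equal to zero elsewhere. Both functions are Lipschitz in $z$. Off $E$,
$$|Z|\ge\lambda\Lambda^{14}k^{-3}e^a\ \text{ on high squares},\qquad v_1\ge\Lambda^{-24}w\ \text{ on low squares}. \tag{5.3}$$

We also need a crude upper bound. By (3.4) and Cauchy–Schwarz, $\int_Qe^{a/2}\lesssim(\int_Q|F|)^{1/2}$. Since $|\nabla a|\le\lambda^2$, this gives $\sup_Qe^a\le\lambda^C\int_Q|F|$. The diameter of $\chi_0^{-1}(Q)$ tends to $0$ as $\lambda\to\infty$. So (4.4) and (2.3) yield
$$|Z(x)|+v_1(x)\le\lambda^C\sup_{B(x,1/4)}w . \tag{5.4}$$

Now let $u=g\cdot U$ be random again, and set
$$v=v_0/\Lambda+v_1,\qquad Y=(u,v,Z).$$

Call a random coefficient $b\ge0$ on $B_{3R}$ *cheap* if $\mathbb E\|b^2\|_q\lesssim\lambda^{1-c}$ for some $q>1$ and $c>0$ depending only on $K,s$. Finite sums of cheap coefficients are cheap. By (2.6), cheapness can be tested in $x$ or in $z=\chi_0(x)$. By interpolation, $b$ is cheap if
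$$\mathbb E\int b^2\lesssim\lambda^{1-c}\quad\text{and}\quad\mathbb E\int b^3\lesssim\lambda^C. \tag{5.5}$$

The coefficients $\lambda^{1/4}$ and $\beta/\Lambda$ are cheap. So are $\Lambda^{-1/2}b_\Lambda$ and $1_Eb_\Lambda$, by (4.2) and (4.7) with $q$ close to $1$.

### Step 3. The first-order inequality

Put $W=|Z|+v_1$. Put $\varkappa=(\ell\psi)^{-1}+\varsigma k$ on high squares, and $\varkappa=(\ell\psi)^{-1}+k$ on low squares. Since $e^{a+ia^*}$ is holomorphic,
$$|\nabla v_1|+|\bar\partial Z|+\varsigma|\nabla Z|\lesssim\varkappa W .$$
Let $b'=\varkappa$ on the set where $|\nabla u|+\Lambda^{-1}\beta|u|<\varkappa W$, and $b'=0$ elsewhere. Then
$$\varkappa W\lesssim|\nabla u|+(b'+\beta/\Lambda)|Y| .$$

One partial derivative of $u$ has standard deviation at least $|\nabla U|/\sqrt2$. So (2.8) and (4.4) give, at each point,
$$\mathbb P(b'\ne0)\lesssim\frac{\varkappa W}{|\nabla U|+\Lambda^{-1}\beta w}\le\frac{\Lambda G\varkappa W}{|F|}.$$
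Put $G_1=Ge^a/|F|$. By (3.4), $\|G_1\|_2\lesssim1$.

On low squares $\psi\varkappa\le2k$. On high squares $\psi\varkappa\le(\Lambda^{-7}+\varsigma)k$. Therefore
$$\mathbb E\,b'^2\lesssim\lambda\Lambda^{-1}G_1\ \text{ (low)},\qquad\mathbb E\,b'^2\lesssim\lambda\Lambda^{19}(\Lambda^{-7}+\varsigma)^3G_1\ \text{ (high)},\qquad\mathbb E\,b'^3\lesssim\lambda^CG_1 .$$
By (5.1), $\mathbb E\int b'^2\lesssim\lambda/\Lambda$. This is the only place where the regularity of $\sigma$ is used. By (5.5), $b'$ is cheap.

By (2.7), $|A_u-A_{u_0}|\lesssim\varsigma$. Hence, in the variable $x$,
$$|\mathcal D_{A_u}Z|\lesssim|\mathcal D_{A_{u_0}}Z|+\varsigma|\nabla Z| .$$
Using (2.5), and (4.2) for $v_0$, we obtain a cheap $b$ such that
$$|\nabla_xv|+|\mathcal D_{A_u}Z|\le C|\nabla_xu|+b|Y|\quad\text{on }B_{3R}. \tag{5.6}$$

### Step 4. The second-order inequality

We work in the variable $x$ and bound $|Lu|=\lambda w|X|$ in three regions.

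*On $E$.* By (4.2), $|Lu|\le2b_\Lambda^2|Y|$.

*On low squares, off $E$.* Use $|X|\le\Lambda+X^2/\Lambda$ and (5.3). This gives
$$|Lu|\le\lambda\Lambda^{25}v+2\Lambda^{-1}b_\Lambda^2|Y| .$$

*On high squares, off $E$.* Put
$$b''=\frac{2\lambda w(1+|X|)}{|\nabla u|+\sqrt{\lambda w|Z|}},$$
and set $b''=0$ elsewhere. Considering which term of the denominator is larger, we get $|Lu|\le b''|\nabla u|+b''^2|Z|$. By (2.8), (5.2) and (5.3),
$$\mathbb E\,b''^2\lesssim\frac{(\lambda w)^{3/2}}{|Z|^{1/2}|\nabla U|}\lesssim\lambda\,\Lambda^{3-7+3}=\frac\lambda\Lambda .$$
Also $b''\le2k(1+|X|)$. So $b''$ is cheap by (5.5).

Combining the three cases with (2.7), we obtain a cheap $b$ that satisfies both (5.6) and
$$|\operatorname{div}A_u\nabla u|\le C\lambda\Lambda^{25}v+b|\nabla u|+b^2|Y|\quad\text{on }B_{3R}. \tag{5.7}$$

### Step 5. Conclusion

By Markov's inequality, choose a realization such that $\|b^2\|_q\lesssim\lambda^{1-c}$, (4.3) holds on $B_{3R}$, and
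$$\big\||u|+|Lu|\big\|_{L^2(B_1)}\lesssim\lambda e^{-M},\qquad\big\||u|+|Lu|\big\|_{L^2(B_{3R+1})}\lesssim\lambda .$$

Pass to the coordinates of $A_u$ normalized at $3$. By (2.5) and (2.6), the inequalities (5.6) and (5.7) become the hypotheses of Proposition 6, with $V=C\lambda\Lambda^{25}/J$. Indeed,
$$\|V\|_{L^p(dz)}=C\lambda\Lambda^{25}\Big(\int J^{1-p}dx\Big)^{1/p}\lesssim\lambda^{1+\delta_0}.$$
Interior estimates for $u$, together with (4.1), (5.4) and (2.4), give $S(r_*)\le\lambda^Ce^{-M}$ and $S(3)\le\lambda^C$. Taking $\tau=M/\log(4/r_*)$, we get
$$\int_{B_3}u^2J\,dx\le\exp(C\lambda^\gamma-2\theta M).$$

For a small fixed $t>0$, write
$$w^t=(w/|u|)^t\,(u^2J)^{t/2}\,J^{-t/2}.$$
Hölder's inequality, (4.3) and (2.4) give $\int_{B_3}w^t\lesssim(\int_{B_3}u^2J)^{t/2}$. Now (2.1) completes the proof. ∎

## 6. Proof of Theorem 1

In this section constants may also depend on $\Omega$, $\omega$ and $[\sigma]_{s,\Omega}$. The $L^2$ norms carry the weight $\rho$. It suffices to consider real functions.

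### A global estimate

**Proposition 10.** *There is $\gamma_1=\gamma_1(\Omega,K,s)\in(\frac12,1)$ with the following property. Let $|\omega|>0$, let $\eta\ge0$ be a constant, and let $U\in D(P)^n$ satisfy $|PU|\le\lambda(|U|+\eta)$. Then*
$$\|U\|_\infty\le e^{C\lambda^{\gamma_1}}\big(\|U\|_{L^2(\omega)}+\eta\big).$$

*Proof.* Near a boundary point, after a rotation, $\Omega=\{x_2>f(x_1)\}$ with $f$ Lipschitz. Flatten the boundary by $x\mapsto(x_1,x_2-f(x_1))$. This map is bi-Lipschitz with Jacobian $1$, so it transports $\sigma$ by composition.

With $\mathsf S=\operatorname{diag}(1,-1)$, extend the matrix by $\mathsf SA(\mathsf Sx)\mathsf S$. Extend $U$ oddly in the Dirichlet case and evenly in the Neumann case. The differential inequality persists. The function $\sigma$ is extended evenly, so its seminorm stays bounded. This reflection and interior regularity also give
$$\|y\|_\infty\lesssim\|y\|+\|Py\|\qquad(y\in D(P)). \tag{6.1}$$

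After reflecting, append the constant component $\eta$, and call the result $\tilde U$. Then $|L\tilde U|\le2K\lambda|\tilde U|$. Normalize so that $\sup|\tilde U|=1$.

Fix a compact set $\omega_0\subset\omega$ of positive measure and a small radius $h_0$. Apply Theorem 2(b) along chains of discs of fixed size in finitely many charts. This gives
$$\sup_{B(x,h_0)}|\tilde U|\ge e^{-C\lambda^\gamma}\qquad(x\in\omega_0).$$

Let $h=\lambda^{-t}$ with $0<t\le s/20$. At every scale between $h$ and $h_0$, the rescaled seminorm is at most $Ch^{s-2}\le\lambda^{s/8}$. Iterating Theorem 2(b) over these dyadic scales gives
$$\sup_{B(x,h)}|\tilde U|\ge\exp(-Ch^{-C_1}\lambda^\gamma),\qquad C_1=C_1(K,s).$$
Fix $t$ so small that $\gamma+C_1t<1$.

On at least half of $\omega_0$ we have $|\tilde U|\lesssim\|U\|_{L^2(\omega)}+\eta$. This set fills a fixed proportion of some disc $B(x,h)$ with $x\in\omega_0$. Apply Theorem 2(a) there, after rescaling, with parameter $2K\lambda h^2$ and $\varepsilon=t$. Its cost is $\exp(C\lambda^{(1-2t)(1+t)})$, and $(1-2t)(1+t)<1$. The proposition follows. ∎

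Now suppose that $\|P^jy\|\le\lambda^j$ for $0\le j\le n+2$. The vector $U=((P/2\lambda)^jy)_{j=0}^n$ satisfies $|PU|\le2\lambda(|U|+\eta)$, where by (6.1)
$$\eta=\|(P/2\lambda)^{n+1}y\|_\infty\lesssim\lambda2^{-n}.$$
Proposition 10 therefore gives
$$\|y\|\le e^{C\lambda^{\gamma_1}}\Big(\max_{j\le n}\lambda^{-j}\|P^jy\|_{L^2(\omega)}+2^{-n}\Big). \tag{6.2}$$
We prove Theorem 1 with any $\gamma\in(\gamma_1,1)$.

### Proof of (a)

Let $\|y\|=1$ and $\epsilon=\|y\|_{L^2(\omega)}$. Fix a disc $\omega'\Subset\omega$. Use (6.2) on $\omega'$ with $n=\lceil C'\lambda^{\gamma_1}\rceil$, where $C'$ is so large that the term $2^{-n}$ is absorbed.

The function $f(t)=1_{\omega'}\cos(t\sqrt P)y$ is entire, and $\|f(t)\|\le e^{|t|\sqrt\lambda}$. Finite speed of propagation holds for measurable coefficients, by the usual energy argument. So $\|f(t)\|\le\epsilon$ on a fixed real interval $[-t_0,t_0]$.

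Let $t_1=2n/\sqrt\lambda$, so that $2\le t_1\le\lambda$. In the disc $|t|<2t_1$, the harmonic measure of $[-t_0,t_0]$ is at least $c/\log\lambda$ at points with $|t|\le t_1$. At those points the two-constants theorem gives $\|f(t)\|\le e^{4n}\epsilon^{c/\log\lambda}$. By Cauchy's estimates, for $j\le n$,
$$\|P^jy\|_{L^2(\omega')}\le(2j)!\,t_1^{-2j}e^{4n}\epsilon^{c/\log\lambda}\le\lambda^je^{4n}\epsilon^{c/\log\lambda}.$$
Then (6.2) gives $\epsilon\ge\exp(-C\lambda^{\gamma_1}\log\lambda)$. ∎

### Proof of (b)

Let $y(t)=e^{-tP}y_0$ with $\|y_0\|=1$, and put $\epsilon=\|y\|_{L^2((0,T)\times\omega)}$.

The function $1_\omega y(t)$ is holomorphic in $\operatorname{Re}t>0$, with norm at most $1$. Its norm is at most $2\epsilon/\sqrt T$ on a compact subset of $[T/4,T]$ of length at least $T/2$. By the two-constants theorem, its norm is $\lesssim(\epsilon/\sqrt T)^\theta$ on $|t-T/2|\le T/4$, with an absolute $\theta\in(0,1)$.

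For $\lambda T\ge8$, put $n=\lfloor\lambda T/4\rfloor$. The spectral theorem gives $\|P^jy(T/2)\|\le\lambda^j$ for $j\le n+2$. Cauchy's estimates give
$$\|P^jy(T/2)\|_{L^2(\omega)}\lesssim\lambda^j(\epsilon/\sqrt T)^\theta\qquad(j\le n).$$
So (6.2) yields
$$\|y(T)\|\le\|y(T/2)\|\le e^{C\lambda^\gamma}\big((\epsilon/\sqrt T)^\theta+e^{-\lambda T/6}\big).$$

Put $m=\gamma/(1-\gamma)$ and take $\lambda=C_2T^{-1/(1-\gamma)}$ with $C_2$ large. By Young's inequality and homogeneity, for all $y_0$ and all $T\le1$,
$$\|y(T)\|^2\le e^{C_3T^{-m}}\int_0^T\|y\|_{L^2(\omega)}^2\,dt+e^{-T^{-m}}\|y_0\|^2 .$$

Define $\vartheta\in(0,1)$ by $\vartheta^{-m}=1+1/C_3$. Put $t_j=\vartheta^jT$ and $e_j=\exp(-C_3(t_j-t_{j+1})^{-m})$. On $(t_{j+1},t_j)$ the last inequality reads
$$e_j\|y(t_j)\|^2-e_{j+1}\|y(t_{j+1})\|^2\le\int_{t_{j+1}}^{t_j}\|y\|_{L^2(\omega)}^2\,dt .$$
Summing over $j$ gives
$$\|y(T)\|\le e^{CT^{-m}}\|y\|_{L^2((0,T)\times\omega)} .$$
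By the standard duality between observability and null controllability, this is (b). ∎

## 7. Proof of Theorem 3

The example is a Grushin operator in disguise. The limit $a\to1$ below corresponds to the controllability threshold found in [5].

Choose $a\in(0,1)$ with $1/(2-a)>\gamma$. Give the $\xi$-plane the length metric $|\xi_1|^{-a/2}|d\xi|$. Up to scaling, this is the Grushin plane $dx^2+|x|^{-2\alpha}dy^2$ with $\alpha=a/(2-a)<1$. Romney and Vellis [22] proved that for $\alpha<1$ this space is bi-Lipschitz homeomorphic to the Euclidean plane. Let $\Phi$ be such a homeomorphism.

Let $\mathcal R=(-1,1)\times(0,\pi)$. In this metric $\partial\mathcal R$ is a bi-Lipschitz copy of a circle. Indeed, it crosses $\{\xi_1=0\}$ along geodesic segments, and elsewhere the metric is Riemannian.

By Tukia's theorem [24], a bi-Lipschitz embedding of a circle in the plane extends to a bi-Lipschitz homeomorphism of the plane. So we may assume that $\Phi(\mathcal R)$ is the unit disc and that $\Phi$ preserves orientation.

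Off the line $\xi_1=0$, both singular values of $D\Phi$ are comparable to $|\xi_1|^{-a/2}$. Since lines are removable, $\Phi$ is quasiconformal for the Euclidean metrics. Set
$$A\circ\Phi=\frac{D\Phi\,D\Phi^T}{J_\Phi},\qquad\rho\circ\Phi=\frac{|\xi_1|^{-a}}{J_\Phi}.$$
Then (1.1) holds and $\det A=1$. The Dirichlet operator $P$ is unitarily equivalent to $-|\xi_1|^a\Delta$ on $L^2(\mathcal R,|\xi_1|^{-a}d\xi)$.

This operator has eigenfunctions $f_k(\xi_1)\sin k\xi_2$. Here $f_k>0$ is the normalized ground state of
$$-f''+k^2f=\lambda_k|\xi_1|^{-a}f,\qquad f(\pm1)=0 .$$
A test function supported in $|\xi_1|\le1/k$ gives $\lambda_k\lesssim k^{2-a}$. Since the spectrum is discrete, $\lambda_k\to\infty$.

For large $k$ we have $f_k''\ge k^2f_k/4$ on $[\frac14,1]$. Also $f_k(\frac14)\le\|f_k'\|_2\le\lambda_k^{1/2}$. The maximum principle gives
$$f_k\le\lambda_k^{1/2}e^{-k/8}\quad\text{on }[\tfrac12,1].$$
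Since $k\gtrsim\lambda_k^{1/(2-a)}$, the theorem follows with $\omega=\Phi\big((\tfrac12,1)\times(0,\pi)\big)$. ∎
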